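# A Conditional Proof of Gurevich's Conjecture for Logarithmic Space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gurevich conjectured that no logic captures PTIME on unordered structures. The same question is open for LOGSPACE, NL, NC¹ and TC⁰. Many candidate logics have been refuted, but these arguments do not address all logics at once.

We give a conditional negative answer for the smaller classes. We assume that linear equations are hard for small space in a strong sense, that satisfiability is hard for subexponential circuits, and that promise-BPP equals promise-P. We then prove that every logic capturing LOGSPACE, NC¹ or TC⁰ yields a p-optimal propositional proof system. A nondeterministic form of the first assumption gives the same for NL. Krajíček and Pudlák conjectured that no such proof system exists. Under our assumptions, Gurevich's conjecture also implies its analogues for all these classes. The proof combines CFI structures with an obfuscator for matrix programs that is secure against small space.

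## 1. Introduction

Chandra and Harel [CH82] asked for a language that expresses exactly the polynomial-time properties of finite structures. Gurevich [Gur88] made the question precise and conjectured that there is none. An algorithm receives its input in some order and may use this order to make choices. A sentence must have the same truth value on isomorphic structures. Since it is undecidable whether the choices of an algorithm matter, a logic has to restrict them by a rule that can be checked.

Witnessed symmetric choice is such a rule. Lichter [Lic23] studied it together with counting and interpretations, using the CFI construction [CFI92] to separate the resulting logics. Recently, Choiceless Polynomial Time [Ope26] and its extension by witnessed symmetric choice and rank [WSC26] were separated from PTIME. Each of these results excludes one rule and leaves open whether another one succeeds.

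The situation is the same for LOGSPACE. Logics based on transitive closure, limited recursion and choiceless computation all fall short [EI00, GGHL13, GS19], but it is not known whether every logic does. A negative answer needs hypotheses or a major separation: if LOGSPACE = NP, structures can be canonized in logarithmic space and a logic exists. Hardness of canonization does not obviously suffice either, because a logic may use a different invariant algorithm for each property.

**Results.** We use three hypotheses.

- **(H1)** There is an $\varepsilon>0$ such that, for every $C$ and all large $m$, the following function is not a majority vote of at most $2^{\log^C m}$ branching programs of size $2^{\log^{1+\varepsilon}m}$. Given a lower unitriangular $A\in\mathbb F_2^{m\times m}$ and $b,c\in\mathbb F_2^m$, output $c^TA^{-1}b$.
- **(H2)** There is an $\varepsilon>0$ such that, for all large $v$, satisfiability of 3-CNFs with $v$ variables and at most $v$ clauses has no circuits of size $2^{v^\varepsilon}$.
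- **(H3)** promise-BPP = promise-P.

The function in (H1) is complete for ⊕L [Dam90], and the standard upper bound is a branching program of size $2^{O(\log^2m)}$. Hypothesis (H1) amounts to a correlation bound for solving random systems (Lemma 2.1). It is a quantitative strengthening of ⊕L ⊄ L/poly, and it is stronger than the assumption used in fine-grained cryptography [DVV16]. Hypothesis (H3) follows from exponential circuit lower bounds for E [IW97].

We use Gurevich's effective notion of a logic, in which the evaluation algorithm and its resource bound are computed from the sentence. FO[⊕] denotes first-order logic with parity quantifiers.

**Theorem 1.1.** *Assume (H1)–(H3). If some logspace logic defines every property definable in order-invariant FO[⊕], then there is a p-optimal proof system. If (H1) holds for nondeterministic branching programs, the same is true for NL logics.*

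Krajíček and Pudlák [KP89] conjectured that there is no p-optimal proof system. This holds, for instance, if UP has no complete problem [KMT03].

**Corollary 1.2.** *Assume (H1)–(H3) and the Krajíček–Pudlák conjecture. Then no logic captures any of AC⁰[2], ACC⁰, TC⁰, NC¹ and LOGSPACE. With the nondeterministic form of (H1), no logic captures NL.*

**Corollary 1.3.** *Assume (H1)–(H3). If some logic captures LOGSPACE, or one of the circuit classes above, then some logic captures PTIME. With the nondeterministic form of (H1), this also holds for NL.*

All three statements are conditional. We do not settle the question for PTIME itself.

**Our Techniques.** A logic supplies algorithms that are guaranteed to be invariant. We turn this guarantee into a proof of unsatisfiability. From a formula $\varphi$ we sample two CFI structures. Both carry an obfuscated program that tells them apart, and a certificate that this program is invariant or $\varphi$ is satisfiable. If the structures also carry a refutation of $\varphi$, then running the program is an invariant procedure, so some sentence of the logic separates them. If $\varphi$ is satisfiable, we show that with high probability a given invariant small-space algorithm does not separate them.

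The second part is the main difficulty. The structures are easy to distinguish, so the proof must exploit invariance. We exchange the program for one that is also defined on a long path of intermediate CFI twists. Along this path, its acceptance probability on a randomly ordered input moves from 0 to 1 in tiny steps. An invariant algorithm has one answer per twist, so its answer jumps at some step. We show that a jump either solves linear equations or detects a unique satisfying assignment.

The program has to be evaluated in small space, so we construct the obfuscator directly from (H1).

**Related Work.** Chen and Flum [CF10] showed that a particular order-invariant fixed-point logic captures PTIME if and only if p-optimal proof systems exist. They proved related results for transitive closure logics and LOGSPACE [CF11]. These results concern fixed logics, whereas Theorem 1.1 quantifies over all logics. The step from a p-optimal proof system to a logic in Corollary 1.3 is their argument. Torán [Tor04] used CFI gadgets to show that graph isomorphism is hard for ⊕L.

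Several ingredients come from cryptography.

- Degwekar, Vaikuntanathan and Vasudevan [DVV16] built encryption against NC¹ from the hardness of ⊕L, using the self-reduction of [IK02]. Our hidden twists are ciphertexts of their kind.
- Our certificates adapt the proofs of Groth, Ostrovsky and Sahai [GOS12, GS08]. Fine-grained non-interactive proofs were studied by Wang and Pan [WP22].
- Combining such proofs with the absence of optimal proof systems is an idea of Ilango [Ila25].
- Random changes of basis in matrix programs go back to Kilian [Kil88] and were used for obfuscation in [GGH+13].
- Claim 5.2 follows the ideas of subspace hiding [Zha19] and of hiding a point by obfuscation and NP-hardness [KMN+14].

Section 4 is an analogue of Rice's theorem in the spirit of [BS00, IKK+17].

**Structure of this Article.** Section 2 fixes notation and restates the hypotheses in the form we use. Section 3 constructs the obfuscator. Section 4 constructs the path of intermediate programs. Section 5 proves the lower bound for invariant algorithms. Section 6 derives the main results, and Section 7 discusses open questions.

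## 2. Preliminaries

All linear algebra is over $\mathbb F=\mathbb F_2$. We write $[X]$ for the truth value of a statement $X$. Random objects are uniform and independent unless stated otherwise.

**Logics.** A *logic* assigns to each finite relational vocabulary a decidable set of sentences, and to each sentence $\chi$ an isomorphism-closed class $\mathrm{Mod}(\chi)$. Structures are encoded as strings using an arbitrary order of the universe.

A logic is a *logspace logic* if an algorithm computes from $\chi$ a deterministic machine and a number $c$ such that the machine decides $\mathrm{Mod}(\chi)$ in space $c\log N+c$ on inputs of length $N$. NL logics and PTIME logics are defined likewise. A logic *captures* a complexity class if it has such an effective evaluation in the class and defines all isomorphism-closed properties in it.

Circuit classes are DLOGTIME-uniform. For them, effective evaluation is an effective translation into the corresponding extension of first-order logic with arithmetic [BIS90], and it yields a logspace logic. Order-invariant FO[⊕] is contained in AC⁰[2].

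**Proof Systems.** A *proof system* is a polynomial-time function from strings onto the unsatisfiable 3-CNFs. A proof system $\Omega$ is *p-optimal* if, for every proof system $\mathcal P$, there is a polynomial-time function $f$ with $\Omega\circ f=\mathcal P$.

**Tests.** Fix $\varepsilon\le1$ satisfying (H1) and (H2). All objects form families indexed by a large number $n$. Put
$$\ell=\lfloor(\log n)^{1/(1+\varepsilon/2)}\rfloor,\qquad m=2^\ell .$$
We write *polylog* for $\ell^{O(1)}$. A quantity is *negligible* if, for every $C$, it is eventually below $2^{-\ell^C}$.

A *test* is a branching program of size $n^{O(\log\log n)}$. This size is $2^{o(\ell^{1+\varepsilon})}$, so a test has a circuit of size $2^{o(\ell^2)}$. We write $X\approx Y$ if every family of tests distinguishes the random strings $X$ and $Y$ with negligible advantage.

A map is *simple* if each output bit is a polynomial of degree $O(1)$ in $n^{O(1)}$ input bits. Tests are closed under sums modulo 2 of two tests and under substitution of simple maps. Since tests are nonuniform, we may fix auxiliary random choices in a reduction. For the same reason, a bound that holds for every family of choices holds uniformly over the choices. In particular, $\approx$ is preserved along sequences of $2^{\mathrm{polylog}}$ steps.

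For the statements about NL, tests are nondeterministic. They have the same closure properties by the Immerman–Szelepcsényi theorem, and no proof changes.

**Lemma 2.1.**

(a) *For a random lower unitriangular $A\in\mathbb F^{m\times m}$ and random $c,s\in\mathbb F^m$,*
$$(A,c,As,c^Ts)\approx(A,c,As,c^Ts+1).$$

(b) *For $r,w\le m^{O(1)}$ and random $B\in\mathbb F^{r\times m}$, $Z\in\mathbb F^{m\times w}$ and $Y\in\mathbb F^{r\times w}$, we have $(B,BZ)\approx(B,Y)$.*

*Proof.* (a) Given any instance $(A,b,c)$ of (H1), choose a random lower unitriangular $A_0$ and random vectors $r,s$. Form
$$(A',c',b',g)=(A_0A,\ c+A^Tr,\ A_0(b+As),\ c^Ts+r^Tb+r^TAs).$$
The first three components are uniform and independent, and $g=c'^TA'^{-1}b'+c^TA^{-1}b$. So the tuple has the first distribution if the answer is 0, and the second otherwise. For fixed coins, the map is affine.

Suppose a test has advantage $\eta\ge2^{-\ell^C}$. Adding 1 to $g$ if necessary, it accepts more often when the answer is 1. By Hoeffding's inequality, some $O(m^2/\eta^2)$ fixed choices of coins estimate its acceptance probability within $\eta/3$ on all instances. Adding constant programs turns the resulting threshold into a majority vote. This contradicts (H1).

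(b) Replace the entries of $BZ$ by random bits one at a time. Consider entry $(i,j)$ and a sample $(A,c,As,g)$, and let $s$ play the role of column $j$ of $Z$. Take $c^T$ as row $i$ of $B$, with entry $g$. Take every other row as $r^TA$ for a fresh random $r$, with entry $r^TAs$. Overwrite the entries already replaced, and generate the other columns directly. Now (a) applies. ∎

A *filter* on $v$ variables is a conjunction of at most $3v$ constraints, each an affine equation or a clause with at most three literals. A formula of size $v^{O(1)}$ evaluates a filter from its encoding and an assignment.

**Lemma 2.2.** *For large $v$, no randomized circuit of size $2^{v^{\varepsilon/2}}$ separates the unsatisfiable from the uniquely satisfiable filters on $v$ variables by a gap of $2^{-v^{\varepsilon/2}}$ in acceptance probability.*

*Proof.* Amplifying and fixing the coins gives a deterministic circuit of size $2^{O(v^{\varepsilon/2})}$ for this promise problem. By Valiant and Vazirani [VV86], adding at most $v+2$ random affine equations makes a satisfiable 3-CNF uniquely satisfiable with probability $\Omega(1/v)$. Repeating this and fixing the coins again contradicts (H2). ∎

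## 3. Obfuscating Matrix Programs

We first introduce a calculus that derives equivalences between programs. We then construct an obfuscator that hides which of two derivably equivalent programs it was given.

### 3.1 Programs and Derivations

Let $x=(x_1,\dots,x_{m'})$ with $m'<2m$, and put $x_0=1$. The indices $0,\dots,m'$ are *letters*. A *layer* is a matrix $L(x)=\sum_ax_aL_a$ with constant matrices $L_a$.

A *program* is a sequence of layers $L_1,\dots,L_D$ whose product is a $1\times1$ matrix. It computes this product as a function $\mathbb F^{m'}\to\mathbb F$. Its *length* is $D$, and its *width* is the largest dimension of a layer. Its *tensor* is the map
$$(a_1,\dots,a_D)\mapsto L_{1,a_1}\cdots L_{D,a_D}.$$
The space of row vectors between layers $j$ and $j+1$ is *boundary $j$*.

The product of programs is their concatenation. Their sum runs them block-diagonally and adds the results. We equalize lengths by appending layers $1$. Thus a formula over $+,\cdot,0,1$, applied to programs, is again a program.

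We allow two kinds of moves.

- A *tensor move* replaces a program by one with the same tensor.
- A *local move* replaces two consecutive layers by two layers with the same product, as a matrix-valued function on $\mathbb F^{m'}$.

We write $P\sim P'$ if $2^{\mathrm{polylog}}$ moves lead from $P$ to $P'$ through programs of length polylog and width $m^{O(1)}$. Local moves can bring appended identity layers to any position. Hence $\sim$ does not depend on padding and is compatible with sums and products.

A *parameterized program* $U$ may also have layers that depend on one bit of a parameter string $h$, and not on $x$. We write $U_h$ for the result of substituting a string $h$, and $U_\sigma$ for the result of substituting a tuple $\sigma$ of affine forms in $x$.

**Lemma 3.1.** *Let all programs below have length polylog and width $m^{O(1)}$.*

(a) *Let $P=P_1\cdots P_r$ and $P'=P'_1\cdots P'_r$ be divided into blocks of at most two layers. Suppose that $P_jT_j=T_{j-1}P'_j$ as functions, for constant matrices $T_j$ with $T_0=T_r=1$. Then $P\sim P'$.*

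(b) *(Boolean rule.) If formulas $F$ and $F'$ of size polylog compute the same Boolean function, then $F(e_1,\dots,e_r)\sim F'(e_1,\dots,e_r)$ for all programs $e_i$.*

(c) *If $\sigma$ consists of polylog many affine forms, then $[\sigma=h]\cdot U_\sigma\sim[\sigma=h]\cdot U_h$. Here $[\sigma=h]$ is the product $\prod_j(\sigma_j+h_j+1)$.*

*Proof.* (a) Start with $T_r$ at the right end. For $j=r,\dots,1$, absorb $T_j$ into $P_j$, replace the result by $T_{j-1}P'_j$, and split off $T_{j-1}$. These are local moves.

(b) Up to padding, the ring axioms and $e+e=0$ are tensor moves. For commutativity, a local move exchanges adjacent layers $L\otimes I$ and $I\otimes L'$. Repeating this turns $ee'$ into $e'e$, and at most squares the width.

We next derive $ee\sim e$ for $e=L_1\cdots L_r$. The same exchanges turn $ee$ into a program whose $j$-th block computes $L_j\otimes L_j$. This matrix maps symmetric tensors to symmetric tensors. At boundary $j$, let $\iota_j$ be the inclusion of the symmetric tensors, let $\rho_j$ satisfy $\iota_j\rho_j=I$, and let $\delta_j$ extract the diagonal of a symmetric tensor. Put $N_j=\iota_{j-1}(L_j\otimes L_j)\rho_j$. As functions,
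$$N_j\iota_j=\iota_{j-1}(L_j\otimes L_j),\qquad N_j\delta_j=\delta_{j-1}L_j .$$
The second identity holds because off-diagonal terms cancel in pairs and $z^2=z$ in $\mathbb F$. Two applications of (a) give $ee\sim N_1\cdots N_r\sim e$.

For a bit string $s$ of length at most $r$, put $\chi_s=\prod_{i\le|s|}(e_i+s_i+1)$. If $|s|=r$, then $\chi_se_i\sim s_i\chi_s$ for every $i$. Induction on formulas gives $\chi_sE\sim0$ for $E=F(e)+F'(e)$. Now use $\chi_sE\sim\chi_{s0}E+\chi_{s1}E$ depth-first to derive $E\sim0$. Only polylog many summands are pending at any time, so all bounds are respected.

(c) The factor $\sigma_j+h_j+1$ is a single scalar layer. Local moves carry it through the program and back. When it stands next to a layer depending on $\sigma_j$, a local move replaces $\sigma_j$ by $h_j$ in that layer. ∎

### 3.2 The Obfuscator

A *chain of width $w$* is a sequence of layers in which the first layer has one row and all other dimensions are $w$. The next lemma hides any given chain inside a slightly wider random one.

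**Lemma 3.2.** *Let $L_1,\dots,L_r$ be a chain of length polylog and width $w\le m^{O(1)}$. There are a distribution of chains $C'$ of width $m+w$, and jointly distributed constant matrices $T_0=1,T_1,\dots,T_r$, such that*
$$C'_{j,a}T_j=T_{j-1}L_{j,a}\quad\text{for all }j,a,$$
*and $C'\approx C$ for a uniformly random chain $C$.*

*Proof.* Choose random $Z_j\in\mathbb F^{m\times w}$ and random matrices $B_{j,a}$ with $m$ columns. Put
$$T_j=\begin{pmatrix}Z_j\\ I\end{pmatrix},\qquad C'_{j,a}=\bigl(B_{j,a}\ \big|\ B_{j,a}Z_j+T_{j-1}L_{j,a}\bigr).$$
The equations hold. Replace the layers by uniform ones from right to left. When layer $j$ is reached, $Z_j$ occurs nowhere else. So Lemma 2.1(b) applies to the matrices $B_{j,a}$ stacked over all $a$. ∎

**Lemma 3.3.** *For given bounds on length (polylog) and width ($m^{O(1)}$), there is a randomized polynomial-time map $\mathcal O_0$ on programs that preserves the tensor and is affine for fixed coins. If $P$ and $P'$ have the same tensor, then $\mathcal O_0(P)\approx\mathcal O_0(P')$.*

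*Proof.* Pad all inner boundaries with zeros to the same dimension. Define $\mathcal O_1$ as follows. Add $m$ new coordinates at every inner boundary. In every coefficient matrix, the new rows are random, and the old rows are zero in the new columns. Then apply a random change of basis at every inner boundary. Invertible matrices can be sampled with negligible statistical error, which we ignore. The tensor is preserved.

The *reachable space* at boundary $j$ is spanned by the vectors $L_{1,a_1}\cdots L_{j,a_j}$. Restricting to these spaces gives the *reachable part* of the program. We claim that programs with isomorphic reachable parts have indistinguishable images under $\mathcal O_1$.

We may assume that the reachable spaces are spanned by coordinates. Call the other old coordinates *idle*. We replace the idle rows by random rows, from left to right. Suppose this has been done before boundary $j$. In layer $j$, the idle and new columns are then zero in the reachable rows and random in all other rows.

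Choose a random $Z$ and change the basis at boundary $j$ so that $Z$ times the new rows of layer $j+1$ is added to its idle rows. Because of the final change of basis, the output distribution is unaffected. On layer $j$, this operation acts invertibly on the idle and new columns only. So layer $j$ keeps its distribution and is independent of $Z$. By the transpose of Lemma 2.1(b), the idle rows of layer $j+1$ can now be made random. In the end, the distribution depends only on the reachable part. This proves the claim.

Let $\mathcal O_2$ be the mirror image of $\mathcal O_1$. It has the same property for the *observable quotient*, obtained by factoring out the vectors that all suffix products annihilate. Put $\mathcal O_0=\mathcal O_1\circ\mathcal O_2$.

Let $P_r$ be the reachable part of $P$. Before the change of basis, $\mathcal O_2$ adds coordinates with random incoming entries and no entries leading back to old coordinates. Hence $\mathcal O_2(P)$ and $\mathcal O_2(P_r)$ can be coupled to have isomorphic reachable parts, and $\mathcal O_0(P)\approx\mathcal O_0(P_r)$.

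Let $P_{\min}$ be the observable quotient of $P_r$. Then $\mathcal O_2(P_r)\approx\mathcal O_2(P_{\min})$, and so $\mathcal O_0(P)\approx\mathcal O_0(P_{\min})$. Finally, the tensor determines $P_{\min}$ up to isomorphism. Its $j$-th boundary is the row space of the tensor, written as a matrix indexed by prefixes of length $j$ and suffixes [Nis91]. ∎

**Proposition 3.4.** *For given bounds $D$ (polylog) and $W\le m^{O(1)}$, there is a randomized polynomial-time map $\mathcal O$ on programs of length at most $D$ and width at most $W$ with the following properties.*

1. *For all coins, $\mathcal O(P)$ computes the same function as $P$. It has length $D$ and fixed dimensions $m^{O(1)}$.*
2. *For fixed coins, $\mathcal O$ is affine.*
3. *If $P\sim P'$ within these bounds, then $\mathcal O(P)\approx\mathcal O(P')$.*

*Proof.* Let $\mathcal R$ be the space of arrays $(r_{ab})$ with $\sum r_{ab}x_ax_b=0$ for all $x\in\mathbb F^{m'}$. It is spanned by the arrays expressing $x_ax_b=x_bx_a$ and $x_ax_a=x_ax_0$.

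For $1\le i<D$, we define a random program $J_i$. Its first $i-1$ layers form a random chain of width $m+W$. Its last $D-i-1$ layers form the mirror image of such a chain. Its layers $i$ and $i+1$ realize a matrix $Y$ with random entries from $\mathcal R$, in the sense that the letters $a,b$ contribute $Y_{ab}$. For this, layer $i$ stores the letter $a$, which multiplies the width by $m'+1$. Each $J_i$ computes the zero function. Put
$$\mathcal O(P)=\mathcal O_0(P+J_1+\dots+J_{D-1}).$$
Properties 1 and 2 are clear, and Lemma 3.3 handles tensor moves.

Let $P'$ arise from $P$ by a local move at layers $i,i+1$. Their tensors differ by $L_1\cdots L_{i-1}\,E\,L_{i+2}\cdots L_D$, where $E$ has entries in $\mathcal R$. Use Lemma 3.2 and its mirror image to hide this prefix and this suffix in the two chains of $J_i$. Let $T$ and $T'$ be the resulting matrices at boundaries $i-1$ and $i+1$.

Replacing $Y$ by $Y+TET'$ preserves the distribution of $Y$. It changes the tensor of $J_i$ by exactly the difference between $P$ and $P'$. So Lemma 3.3 allows us to exchange $P$ for $P'$. Then we restore the random chains. ∎

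Only finitely many kinds of derivations occur below. We choose $D$ and $W$ last, large enough for all of them.

## 4. A Path Between the Constant Programs

We define a family of programs with short descriptions. We then show that an efficiently computable property of descriptions with two closure properties cannot distinguish the constant programs 0 and 1.

Put $\lambda=\ell^{\lceil8/\varepsilon\rceil}$, $t=\lambda+1$ and $d=\lambda^2$. A *source* is a program $C_1\cdots C_\lambda v$, where $C$ is a chain of width $m+1$ and the column vector $v$ is multiplied into the last layer. In this section, the sources $q_1,\dots,q_t$ are arbitrary but fixed.

For $1\le i\le t$ and $p\in\mathbb F^t$, the program
$$\Theta_{i,p}=\prod_{j\ne i}(q_j+p_j+1)$$
has length $d$. Order the sequences of $d$ letters lexicographically, and add a largest element $\infty$. Let $\Theta_{i,p}^{<\tau}$ have the tensor of $\Theta_{i,p}$ on the sequences below $\tau$, and tensor zero elsewhere. It has twice the width, since it only has to remember whether the letters so far equal those of $\tau$ or are already smaller.

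A *term* is a program $\psi(x_{a_1},\dots,x_{a_d})$, given by a filter $\psi$ and letters $a_1,\dots,a_d$. A *cube of degree $j$* is a term of the form $[x_{a_1}=s_1,\dots,x_{a_j}=s_j]$.

A *description* $h$ consists of

- a bit $c$, an integer $0\le\theta\le2^{t-1}$ and a filter $\psi$ on $t$ variables,
- a triple $(i,p,\tau)$ as above, and
- a list of at most $d+1$ terms.

Read $u\in\mathbb F^t$ as a binary number with leading bit $u_1$. Let $Q_h$ be the sum of $\Theta_{i,p}^{<\tau}$ and the listed terms. Put
$$F_{c,\theta,\psi}(u)=c+[u<\theta]+\psi(u),\qquad P_h=F_{c,\theta,\psi}(q_1,\dots,q_i+Q_h,\dots,q_t).$$
Note that $Q_h$ does not involve $q_i$.

We write $h+\nu$ for $h$ with the term $\nu$ appended. For $c\in\{0,1\}$, fix a description $h_c$ with bit $c$, $\theta=0$, an unsatisfiable $\psi$, the least $\tau$ and the empty list. Then $P_{h_c}\sim c$. Descriptions are encoded by strings of a fixed length $k_0$, which is polylog.

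**Lemma 4.1.** *There is a parameterized program $U$ of length polylog and width $m^{O(1)}$ with $U_h\sim P_h$ for all descriptions $h$.*

*Proof.* To obtain $x_a$ for a letter $a$ stored in $h$, read its $\ell+1$ bits into a unit vector, and then use a layer that outputs $x_a$ in coordinate $a$.

To obtain $\Theta^{<\tau}_{i,p}$ for fixed $i$, read $p_j$ before the factor $q_j+p_j+1$. Read the next letter of $\tau$ into a unit vector before each layer, and keep the comparison flag.

A formula of size polylog in these programs, the sources and the bits of $h$ selects $i$, evaluates the filters and applies $F$. After substituting $h$, the parameter layers are constant and can be multiplied into their neighbours. Tensor moves and the Boolean rule then give $P_h$. ∎

In the next lemma, $\sim$ refers to fixed bounds that cover the derivations in its proof.

**Lemma 4.2.** *Let $\Phi$ be a Boolean function on descriptions that has a circuit of size $2^{\ell^2}$ and satisfies the following conditions.*

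- **(R1)** *If $P_h\sim P_{h'}$, then $\Phi(h)=\Phi(h')$.*
- **(R2)** *If $\nu$ is a cube of degree less than $\lambda$ and $h+\nu$ is a description, then $\Phi(h+\nu)=\Phi(h)$.*

*Then $\Phi(h_0)=\Phi(h_1)$, provided that $n$ is large.*

*Proof.* We first extend (R2) to all degrees.

**Claim 4.3.** *If $\nu$ is a cube of degree $j\le d$ and $h$ has at most $d-j$ terms, then $\Phi(h+\nu)=\Phi(h)$.*

*Proof.* We use induction on $j$. For $j<\lambda$ this is (R2). Let $j\ge\lambda$, fix the letters of $\nu$, and write $\nu_s$ for the cube with these letters and values $s\in\mathbb F^j$.

If $s$ and $s'$ differ in one bit, then $\nu_{s'}\sim\nu_s+\nu'$ for a cube $\nu'$ of degree $j-1$. By (R1) and the induction hypothesis for $h+\nu_s$,
$$\Phi(h+\nu_{s'})=\Phi(h+\nu_s+\nu')=\Phi(h+\nu_s).$$
So $\Phi(h+\nu_s)$ has a common value $b$ for all $s$.

Given a filter $\psi$ on $\lambda$ variables, form the term that applies $\psi$ to the first $\lambda$ letters of $\nu$ and requires the other $j-\lambda$ variables to be zero. Append it to $h$ and apply $\Phi$. By (R1), the result is $\Phi(h)$ if $\psi$ is unsatisfiable, and $b$ if $\psi$ is uniquely satisfiable. Since $\lambda^{\varepsilon/2}\ge\ell^4$, Lemma 2.2 gives $b=\Phi(h)$. ⊣

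Advancing $\tau$ by one step changes the tensor of $\Theta_{i,p}^{<\tau}$ either not at all or by one monomial. This monomial is equivalent to a cube of degree $d$. So for descriptions with an empty list, $\Phi$ does not depend on $\tau$.

For the least $\tau$, we have $P_h\sim F_{c,\theta,\psi}(q)$. We denote the corresponding value of $\Phi$ by $f(c,\theta,\psi)$. For $\tau=\infty$, the Boolean rule gives $P_h\sim F'(q)$. Here $F'$ is obtained from $F_{c,\theta,\psi}$ by exchanging its values at $p$ and $p+e_i$.

Let $\delta_r$ be the filter whose only solution is $r$, and let $\bot$ be an unsatisfiable filter. We have shown that
$$f(c,\theta,\delta_r)=f(c,\theta,\delta_{r+e_i})\quad\text{whenever }r\ge\theta\text{ and }r+e_i\ge\theta .$$

Let $\theta<2^{t-1}$. Starting from $r=\theta$, we can set the leading bit and then change the other bits freely. Together with (R1), this gives
$$f(c,\theta+1,\bot)=f(c,\theta,\delta_\theta)=f(c,\theta,\delta_r)\quad\text{for all }r\text{ with }r_1=1 .$$
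Given a filter $\psi$ on $u_2,\dots,u_t$, consider $f(c,\theta,\psi\wedge u_1)$. It equals $f(c,\theta,\bot)$ if $\psi$ is unsatisfiable, and $f(c,\theta+1,\bot)$ if $\psi$ is uniquely satisfiable. By Lemma 2.2, these values agree. Hence $\Phi(h_c)=f(c,2^{t-1},\bot)$.

Finally, $F_{c,2^{t-1},\bot}(u)=c+1+u_1$. Take $i=1$ and append the cube $1$ of degree zero. This turns the program for $c=0$ into one equivalent to the program for $c=1$. So (R1) and (R2) give $\Phi(h_0)=\Phi(h_1)$. ∎

## 5. A Lower Bound for Invariant Tests

We now hide descriptions in the cosets of a linear subspace. We show that a test which is constant on cosets defines a function $\Phi$ as in Lemma 4.2.

Put $\kappa=(3k_0+\ell^3)^{\lceil2/\varepsilon\rceil}$, $k=k_0+\kappa$ and $m'=m+k$. Write $x=(y,z)\in\mathbb F^m\times\mathbb F^k$. Choose at random

- a lower unitriangular matrix $A\in\mathbb F^{m\times m}$,
- a matrix $S\in\mathbb F^{k\times m}$,
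- an affine map $\Lambda\colon\mathbb F^{k_0}\to\mathbb F^\kappa$, and
- the chains and vectors of the sources $q_1,\dots,q_t$.

Define
$$M=\begin{pmatrix}A^T\\ SA^T\end{pmatrix},\qquad \sigma(x)=Sy+z .$$
Then $\ker\sigma=\operatorname{im}M$. For a description $h$, put $\hat h=(h,\Lambda(h))$ and $x_h=(0,\hat h)$, so that $\sigma(x_h)=\hat h$.

For $h\ne h'$, compute from $\hat h+\hat h'$ an invertible matrix $\Gamma$ with $\Gamma(\hat h+\hat h')=e_k$. Put
$$(\beta_1,\dots,\beta_k)=\Gamma(\sigma(x)+\hat h),\qquad V=\prod_{j<k}(1+\beta_j),\qquad\beta=\beta_k .$$
Thus $V$ tests whether $\sigma(x)\in\{\hat h,\hat h'\}$, and $\beta$ tells the two cases apart.

Let $P^*$ be the program $V\beta$ for the pair $(h_0,h_1)$. It is constant on the cosets of $\operatorname{im}M$, and $P^*(x_{h_c})=c$.

A test $N$ is *invariant* if $N(M,O,x)=N(M,O,x+Ms)$ for all matrices $M$, programs $O$ and vectors $x,s$ of the appropriate dimensions.

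**Proposition 5.1.** *For every family of invariant tests $N$,*
$$\Pr\bigl[N(M,\mathcal O(P^*),x_{h_0})\ne N(M,\mathcal O(P^*),x_{h_1})\bigr]=o(1).$$
*Both runs use the same sample of $\mathcal O(P^*)$.*

*Proof.* Split $\sigma=(\sigma',\sigma'')$ into its first $k_0$ and last $\kappa$ forms. We compare $P^*$ with the program
$$G=[\sigma''=\Lambda(\sigma')]\cdot U_{\sigma'} .$$
For a fixed pair $h\ne h'$, also put
$$R=V\cdot\bigl((1+\beta)P_h+\beta P_{h'}\bigr).$$
For a random program $P$, let
$$\Delta(P)=\Pr\bigl[N(M,\mathcal O(P),x_h)\ne N(M,\mathcal O(P),x_{h'})\bigr].$$
By Proposition 3.4, replacing $P$ by an equivalent program changes $\Delta(P)$ negligibly.

**Claim 5.2.** *For all fixed sources, $|\Delta(G)-\Delta(R)|\le k_02^{-3k_0}$.*

*Proof.* Choose affine coordinates $\gamma_1,\dots,\gamma_{k_0}$ on $\mathbb F^{k_0}$ in which $h=0$ and $h'=e_{k_0}$. We regard them as affine forms in $\sigma'$. Write $\Lambda=\Lambda_0+\sum_l\gamma_l\Lambda_l$. The vectors $\Lambda_l$ are uniform and independent, and $x_h,x_{h'}$ depend only on $\Lambda_0$ and $\Lambda_{k_0}$. For $0\le j<k_0$, put
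$$\zeta_j=\sigma''+\Lambda_0+\sum_{l>j}\gamma_l\Lambda_l,\qquad G_j=[\gamma_1=\dots=\gamma_j=0]\cdot[\zeta_j=0]\cdot U_{\sigma'} .$$
Then $G_0\sim G$. By Lemmas 3.1 and 4.1, $G_{k_0-1}\sim R$. For $j\ge1$, the Boolean rule gives
$$G_{j-1}\sim G_j+[\gamma_1=\dots=\gamma_{j-1}=0]\cdot\gamma_j\cdot[\zeta_j=\Lambda_j]\cdot U_{\sigma'} .$$
On the right, $\Lambda_j$ occurs only in the factor $[\zeta_j=\Lambda_j]$.

Given a filter $\psi$ on $\kappa$ variables, replace this factor by $\psi(\zeta_j+\rho)$ for a random $\rho$. Sample all remaining data, obfuscate, and compare the two answers of $N$. This is a randomized circuit of size at most $2^{\ell^2}$.

If $\psi$ is unsatisfiable, the program is equivalent to $G_j$. If $\psi$ has the unique solution $s$, it is equivalent to $G_{j-1}$ with the uniform vector $\Lambda_j=s+\rho$. By Lemma 2.2, $\Delta(G_j)$ and $\Delta(G_{j-1})$ differ by at most $2^{-3k_0-\ell^3}$ plus a negligible amount. Summing over $j$ proves the claim. ⊣

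**Claim 5.3.** *The probability $\Delta(R)$ is negligible in each of the following cases.*

(a) *The sources are fixed and $P_h\sim P_{h'}$.*

(b) *The sources are random and $h'=h+\nu$ for a cube $\nu$ of degree less than $\lambda$.*

*Proof.* We first replace $R$ by $VP_h$. In case (a), we have $R\sim VP_h$. In case (b), the Boolean rule gives
$$R\sim V\cdot F(q_1,\dots,q_i+\beta\nu+Q_h,\dots,q_t),$$
where $F$ and $i$ belong to $h$. The program $\beta\nu$ is a product of at most $\lambda$ affine forms. After padding, it is a chain of length $\lambda$ and width 1.

Hide this chain in the chain of $q_i$ by Lemma 3.2. This changes $\Delta$ negligibly, because the whole program depends affinely on the entries of the chain of $q_i$. Now $q_i+\beta\nu$ has the same tensor as the source with chain $C'$ and vector $v+T_\lambda$. This vector is uniform and independent of all other data. We may therefore drop $\beta\nu$ and restore the random chain, which leaves $VP_h$.

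It remains to bound $\Delta(VP_h)$. Let $s^T$ be the last row of the uniform matrix $\Gamma S$. The program $VP_h$ does not depend on $s$. Fix everything except $A$ and $s$, and take a sample $(A,y,As,y^Ts+b)$ from Lemma 2.1(a), where $b\in\{0,1\}$. A simple map computes from it both $M$ and
$$\tilde x=\bigl(y,\ Sy+\hat h+b(\hat h+\hat h')\bigr).$$
Indeed, the last row of $\Gamma SA^T$ is $(As)^T$, and the last entry of $\Gamma Sy+be_k$ is $y^Ts+b$.

Compare the answers of $N$ on $x_h$ and $\tilde x$. If $b=0$, these vectors lie in the same coset, and the answers always agree. If $b=1$, then $\tilde x$ lies in the coset of $x_{h'}$, and the answers differ with probability $\Delta(VP_h)$. So this probability is negligible. ⊣

Sample all data and $O=\mathcal O(G)$, and put $\Phi(h)=N(M,O,x_h)$. With $M$, $O$ and $\Lambda$ hardwired, $\Phi$ has a circuit of size $2^{\ell^2}$.

By the two claims, a given pair of descriptions violates (R1) or (R2) with probability $O(k_02^{-3k_0})$. For (R1), we first condition on the sources. There are at most $2^{2k_0}$ pairs, so both conditions hold with probability $1-o(1)$.

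By Lemma 4.2, $\Delta(G)=o(1)$ for the pair $(h_0,h_1)$. For this pair we have $R\sim P^*$, and Claim 5.2 gives $\Delta(P^*)=o(1)$. ∎

## 6. From Logics to Proof Systems

We encode cosets by CFI structures and certify that an obfuscated program is invariant. Then we construct the p-optimal proof system.

### 6.1 CFI Structures

For a string $\omega$, a matrix $M\in\mathbb F^{m'\times m}$ and a vector $x\in\mathbb F^{m'}$, we define a structure $\mathfrak A(\omega,M,x)$ over a fixed vocabulary. Its *ordered part* is an initial segment of $\mathbb N$ with order, addition, multiplication and a unary relation encoding $\omega$ and $M$.

The other elements form pairs $\{g^0,g^1\}$. A binary relation attaches each pair to its own number. There is a pair $p_j$ for each column $j$, a pair $c_{i,j}$ for each row $i$ and each $0\le j\le m$, and a pair $o$. A unary relation marks the element with superscript 0 in $o$, $c_{i,0}$ and $c_{i,m}$.

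For each row $i$ and column $j$, a CFI gadget joins $c_{i,j-1}$, $c_{i,j}$ and a third pair. The third pair is $p_j$ if $M_{ij}=1$, and $o$ otherwise. The gadget consists of four triples in a ternary relation. Their superscripts sum to $x_i$ if $j=1$, and to 0 otherwise.

**Lemma 6.1.**

(a) *$\mathfrak A(\omega,M,x)\cong\mathfrak A(\omega,M,x+Ms)$ for all $s$.*

(b) *For fixed dimensions, the encoding of $\mathfrak A(\omega,M,x)$ in the natural order is a simple function of $(\omega,M,x)$.*

(c) *First-order logic defines the class of all structures isomorphic to some $\mathfrak A(\omega,M,x)$. Given any order of such a structure, FO[⊕] defines a vector in $x+\operatorname{im}M$.*

*Proof.* (a) Exchange the elements of $p_j$, and those of each $c_{i,j'}$ with $M_{ij}=1$ and $1\le j'<j$. This adds column $j$ of $M$ to $x$.

(b) Each bit of the encoding depends on $O(1)$ input bits.

(c) First-order logic checks the ordered part, the pairs and the marks. It also checks that each gadget consists of the four triples of one parity. Renaming elements in the inner pairs $c_{i,j}$ moves all twists of a row to its first gadget. So every structure passing these checks has the required form.

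Given an order, give superscript 0 to the marked element of each pair, or to the smaller element if there is no mark. Sum the parities of the gadgets in each row. A different choice in an inner pair $c_{i,j}$ changes two summands. A different choice in $p_j$ adds column $j$ of $M$. ∎

### 6.2 Certificates

Consider systems of $n^{O(1)}$ equations $\sum_{i,j}\gamma_{ij}z_iz_j=0$ in $n^{O(1)}$ unknowns, where $z_0=1$.

**Lemma 6.2.** *There are a randomized polynomial-time prover and an FO[⊕] verifier with the following properties.*

1. *Given a solution, the prover always produces an accepted certificate.*
2. *Every system with an accepted certificate is solvable.*
3. *The certificates produced from any two solutions are indistinguishable by tests.*
4. *For fixed $z$ and fixed coins, the prover's output is affine in the coefficients $\gamma_{ij}$.*

*Proof.* The prover chooses a random $B\in\mathbb F^{(m+1)\times m}$ whose first $m$ rows are lower unitriangular, and a random $u_0\in\mathbb F^{m+1}$. Put $u_1=u_0+e_{m+1}$. Since $e_{m+1}\notin\operatorname{im}B$, one of $u_0,u_1$ lies outside $\operatorname{im}B$. The certificate consists of $B$, $u_0$ and two independently generated parts, one for each $u\in\{u_0,u_1\}$.

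For the part belonging to $u$, put $g_i=z_iu+B\rho_i$, where $\rho_0=0$ and the other $\rho_i$ are random. For each equation, choose a random $Z\in\mathbb F^{m\times m}$ and put
$$X=\sum\gamma_{ij}\rho_ig_j^T+ZB^T,\qquad Y=\sum\gamma_{ij}z_iu\rho_j^T+BZ .$$
The part lists all $g_i$ and all pairs $(X,Y)$. The verifier checks the form of $B$, that $g_0=u$, and that
$$\sum\gamma_{ij}g_ig_j^T=BX+YB^T$$
for each equation. Expanding the left side proves Property 1. Property 4 is clear.

For Property 2, take $u\notin\operatorname{im}B$ and a row vector $\xi$ with $\xi B=0$ and $\xi u=1$. Multiply the checked identity by $\xi$ and $\xi^T$. It follows that $z_i=\xi g_i$ is a solution.

For Property 3, suppose first that $u\in\operatorname{im}B$. The $g_i$ with $i>0$ are then uniform in $\operatorname{im}B$. Since $B$ has full column rank, the solutions of $BX+YB^T=0$ are exactly the pairs $(ZB^T,BZ)$. Hence $(X,Y)$ is uniform among the solutions of the checked identity, and this part has the same distribution for all $z$.

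For fixed solutions and fixed remaining coins, the certificate is a simple function of $(B,u_0)$. By Lemma 2.1(a), we may pass to $u_0\in\operatorname{im}B$ and change the solution in the first part. We then pass to $u_1\in\operatorname{im}B$, change the solution in the second part, and return to a uniform $u_0$. ∎

Let $\mathrm{Gen}_n$ be the polynomial-size circuit that samples $w=(M,\mathcal O(P^*))$. It does not need the sources. For every output $(M,O)$, the function of $O$ is constant on the cosets of $\operatorname{im}M$.

Introduce an unknown for each input and gate of $\mathrm{Gen}_n$. The statement that $w$ is an output becomes a system of quadratic equations $f_l(z)=c_l$. Here $f_l$ has no constant term, and $c_l$ is a constant or a bit of $w$. Satisfiability of a 3-CNF $\varphi$ with $|\varphi|\le n$ is expressed likewise by equations $f'_l(z')=c'_l$. With one further unknown $s$, let $\mathcal E(n,\varphi,w)$ be the system
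$$f_l(z)=s\,c_l,\qquad f'_l(z')=(1+s)\,c'_l .$$
It is solvable if and only if $w$ is an output of $\mathrm{Gen}_n$ or $\varphi$ is satisfiable. The coins of $\mathrm{Gen}_n$ give the *honest solution*, with $s=1$ and $z'=0$. A satisfying assignment of $\varphi$ gives a solution with $s=0$ and $z=0$ that works for every $w$.

### 6.3 Proof of the Main Results

We first note that programs with the dimensions of $\mathcal O(P^*)$ can be evaluated by circuits of constant depth and size $n^{O(1)}$ with AND and parity gates. A product of $\lceil\ell^{\varepsilon/4}\rceil$ matrices of dimension $m^{O(1)}$ has a depth-two circuit of size $m^{O(\ell^{\varepsilon/4})}\le n$. Since the length is polylog, a constant number of rounds of such products suffices.

Let $\mathcal P$ be a proof system. Fix a polynomial-time machine that, on input $(1^n,\pi)$, computes $\varphi=\mathcal P(\pi)$ and checks that $n$ is large and $|\varphi|\le n$. It then outputs this evaluation circuit and the system $\mathcal E(n,\varphi,\cdot)$, with placeholders for the bits of $w$. Let $\alpha_{\mathcal P}(n,\pi)$ be its computation table.

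Let $\mathcal K_{\mathcal P}$ consist of the structures isomorphic to some $\mathfrak A((\alpha,O,\mathrm{cert}),M,x)$ such that

1. $\alpha=\alpha_{\mathcal P}(n,\pi)$ for some $n$ and $\pi$ passing the checks, and $M$ and $O$ have the dimensions belonging to $n$,
2. $\mathrm{cert}$ is an accepted certificate for $\mathcal E(n,\mathcal P(\pi),(M,O))$, and
3. $O(x)=1$.

**Lemma 6.3.** *The class $\mathcal K_{\mathcal P}$ is definable in order-invariant FO[⊕].*

*Proof.* Conditions 1 and 2 concern only the ordered part, where they are FO[⊕]-definable. Suppose they hold. Since $\mathcal P(\pi)$ is unsatisfiable, $(M,O)$ is an output of $\mathrm{Gen}_n$. So $O$ is constant on $x+\operatorname{im}M$. The sentence uses the external order to define a vector in this coset by Lemma 6.1(c), and evaluates the constant-depth circuit on it. The result does not depend on the order. ∎

*Proof of Theorem 1.1.* Fix a logic as in the theorem. We define a function $\Omega$ on tuples $(\chi,\varphi,\alpha,1^n,1^b)$, where $\alpha$ is an arbitrary string. Consider the following experiment.

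> Sample $M$, $O=\mathcal O(P^*)$, $x_{h_0}$ and $x_{h_1}$. Produce a certificate $\mathrm{cert}$ for $\mathcal E(n,\varphi,(M,O))$ from the honest solution. The experiment *succeeds* if $\chi$ distinguishes the two structures $\mathfrak A((\alpha,O,\mathrm{cert}),M,x_{h_c})$ for $c=0,1$.

The function $\Omega$ first checks that $n\ge\max(n_0,|\varphi|)$, for a constant $n_0$ chosen below. Within $b$ steps, it checks that $\chi$ is a sentence and computes its machine and space bound. It then checks that the encoding length of these structures and the number of configurations of the machine on inputs of this length are both at most $\min(b,n^{\log\log n})$.

The experiment is now a circuit of polynomial size. By (H3), a deterministic polynomial-time algorithm distinguishes success probability at least $2/3$ from at most $1/3$. If all checks pass and this algorithm accepts, $\Omega$ outputs $\varphi$. Otherwise it outputs a fixed unsatisfiable formula.

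*Soundness.* Suppose that, for infinitely many $n$, some tuple with a satisfiable $\varphi$ passes the size checks and has success probability greater than $1/3$. The machine of $\chi$ is then a test on all inputs of the relevant length.

By Lemma 6.2, we may produce the certificate from a satisfying assignment instead of the honest solution, with negligible loss. Fix the prover's coins so that the success probability is at least $1/4$. The certificate is now a simple function $\mathrm{cert}(M,O)$. Define
$$N(M,O,x)=\bigl[\mathfrak A((\alpha,O,\mathrm{cert}(M,O)),M,x)\in\mathrm{Mod}(\chi)\bigr].$$
By Lemma 6.1, $N$ is an invariant test. This contradicts Proposition 5.1. So for a suitable $n_0$, every output of $\Omega$ is unsatisfiable.

*Simulation.* Let $\mathcal P$ be any proof system. By Lemma 6.3, some sentence $\chi$ defines $\mathcal K_{\mathcal P}$. Map $\pi$ to
$$\bigl(\chi,\ \mathcal P(\pi),\ \alpha_{\mathcal P}(n,\pi),\ 1^n,\ 1^{n^c}\bigr),\qquad n=\max(|\pi|,|\mathcal P(\pi)|,n_1).$$
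For sufficiently large constants $c$ and $n_1$, depending on $\mathcal P$ and $\chi$, all checks pass. The structure for $x_{h_1}$ always lies in $\mathcal K_{\mathcal P}$, and the one for $x_{h_0}$ never does. So the experiment always succeeds, and $\Omega$ outputs $\mathcal P(\pi)$.

In particular, $\Omega$ is onto the unsatisfiable formulas. Hence it is a p-optimal proof system. ∎

*Proof of Corollary 1.2.* Each listed class contains order-invariant FO[⊕]. A logic capturing it is a logspace logic, or an NL logic in the case of NL. Apply Theorem 1.1. ∎

*Proof of Corollary 1.3.* Theorem 1.1 gives a p-optimal proof system $\Omega$. For a machine $T$ with a polynomial clock, compute a 3-CNF $\iota_{T,n}$ that is unsatisfiable if and only if $T$ is isomorphism-invariant on structures with $n$ elements.

The sentences of the new logic are pairs $(T,f)$ of machines with polynomial clocks. A structure with $n$ elements satisfies $(T,f)$ if $\Omega(f(1^n))=\iota_{T,n}$ and $T$ accepts it. This is a PTIME logic. If $T$ is invariant, there is a proof system in which $1^n$ proves $\iota_{T,n}$. By p-optimality, some $f$ then makes $(T,f)$ define the class accepted by $T$. ∎

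## 7. Discussion

Under (H1)–(H3) and the Krajíček–Pudlák conjecture, no checkable restriction of choices suffices to capture LOGSPACE. The conclusion does not depend on the operators a logic offers. Already the order-invariant sentences of FO[⊕] are out of reach, and the sentences we construct use the order only to pick one element from each pair.

The proof needs the space bound to be computable from the sentence, as in Gurevich's definition. The proof system $\Omega$ must know that the machine uses little space on all intermediate structures, although it never runs the machine on them. Our argument therefore does not apply to the weaker notion of a logic in which each sentence merely has some bound.

Two questions about the hypotheses remain. First, can (H1) be weakened to ⊕L ⊄ L/poly? We need the majority vote because our derivations and our union bound have quasipolynomially many steps. Second, is there a converse? The construction in Corollary 1.3 gives a logic for LOGSPACE if $\Omega$ and the translations into $\Omega$ run in logarithmic space. The proof system we construct is only shown to have polynomial-time translations.

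Gurevich's conjecture for PTIME remains open. Gaussian elimination reads our hidden twists in polynomial time, so Lemma 2.1 fails there. Extending the method would require isomorphism types that a key can decode but that polynomial-time algorithms cannot otherwise distinguish. Their existence would imply that graph isomorphism is not in PTIME.
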